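\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\good}{1_{\mathrm{good}}}
\newcommand{\inr}[1]{\langle #1\rangle}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Noise sensitivity of the spectrum of a random regular graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix $d\ge3$ and apply $k$ random edge switchings to a uniformly random $d$-regular graph on $N$ vertices. We prove that, on the time scale $k\asymp N^{2/3}$, the eigenvalues at the two edges of the spectrum converge to two independent Airy$_1$ line ensembles, the edge limit of Dyson Brownian motion. The same scale is the exact threshold for noise sensitivity. If $k\ll N^{2/3}$, the second eigenvector barely moves and the Ramanujan property is unaffected. If $k\gg N^{2/3}$, the new second eigenvector is almost orthogonal to the old one, and the extreme eigenvalues are asymptotically independent of the initial graph. A bulk eigenvector is decorrelated by $N^{\eps}$ switchings, for any $\eps>0$.
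\end{abstract}

\section{Introduction}

This paper is about the response of the spectrum of a bounded-degree random graph to small random changes of its edges. Fix $d\ge 3$, put $q=d-1$, and let $G$ be uniformly distributed among the simple $d$-regular graphs on $\{1,\dots,N\}$, with $dN$ even. Its adjacency matrix $A$ has eigenvalues $d=\lambda_1\ge\lambda_2\ge\dots\ge\lambda_N$. For each graph we fix an orthonormal eigenbasis $v_1,\dots,v_N$ with $v_1$ constant. The graph is \emph{Ramanujan} if $\max(\lambda_2,-\lambda_N)\le2\sqrt q$.

A single entry of $A$ cannot be changed without destroying regularity. The smallest possible change is a \emph{switching}. Pick two oriented edges $(x,x')$ and $(y,y')$ independently and uniformly. If the four vertices are distinct and neither $xy$ nor $x'y'$ is an edge, replace $xx',yy'$ by $xy,x'y'$. Otherwise do nothing. The resulting Markov chain $G=G^{[0]},G^{[1]},G^{[2]},\dots$ is stationary and reversible. We write $v_j^{[k]}$ for the eigenvectors of $G^{[k]}$.

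We determine the scaling limit of the extreme eigenvalues along this chain, and the number of steps after which the extreme eigenvalues and eigenvectors are forgotten.

\subsection*{Related work and proof technique}

Noise sensitivity goes back to Benjamini, Kalai and Schramm \cite{BKS}. For eigenvectors of Gaussian matrices it was proved by Chatterjee \cite{Cha14}. Our starting point is the work of Bordenave, Lugosi and Zhivotovskiy \cite{BLZ}. They showed that the top eigenvector of a Wigner matrix is lost when $k\gg N^{5/3}$ entries are resampled, and survives when $k\le N^{5/3-o(1)}$. They also predicted the threshold for the other eigenvectors, and Zhu and Kunisky \cite{ZK} proved the sensitivity half of that prediction. Deterministic perturbations are treated in \cite{CEHK}. Sodin \cite{Sodin} identified the multi-time edge limit of resampled Wigner matrices. For sparse matrices, Bordenave and Lee \cite{BL} located the threshold, up to factors $N^{\eps}$, when the average degree is at least $N^{2/9}$. All these works concern matrices with independent entries, each of which is small compared with the width of the spectrum.

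For fixed degree, the static picture is now known. Friedman \cite{Fri} proved that $\lambda_2\to2\sqrt q$. Huang and Yau \cite{HY} proved a local law and delocalization. Huang, McKenzie and Yau \cite{HMY1,HMY2} proved optimal rigidity and the Tracy--Widom limit, so that about $69\%$ of regular graphs are Ramanujan. The results of \cite{HY,HMY1,HMY2} are inputs to our proofs. The idea that switchings imitate Dyson Brownian motion is due to Bauerschmidt, Huang, Knowles and Yau \cite{BHKY}, who compared the two generators when $d$ grows like a power of $N$. That comparison is an expansion in $d^{-1/2}$. For fixed $d$ a switching has operator norm comparable to that of $A$, and we know of no earlier scaling limit or noise sensitivity threshold for the spectrum.

Our proof rests on two observations. First, a switching becomes a small perturbation if the resolvent of $A$ is replaced by the generating function $W$ of non-backtracking paths. Indeed, the entries of $W$ that govern the perturbation series vanish on a tree. Second, the two halves of an edge look to $W$ like two independent half-edges, because a switching exchanges these two situations and hardly changes $W$. An exchangeable pair argument, in the spirit of \cite{Cha07}, turns this into a statement about a typical \emph{fixed} graph. That is what is needed to compute the generator of the chain. The drift we find is the expression in the loop equation, whose averaged form is central in \cite{HMY2}. We then identify the limit through the characterization of the Airy line ensemble by Huang and Zhang \cite{HZ}.

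\subsection*{Results}

Put
\[
c_d=\frac{d(d-1)}{(d-2)^2},\qquad \kappa=\sqrt q\,(c_dN)^{-2/3},\qquad K=\frac d8\,c_d^{-1/3}N^{2/3}.
\]
Here $\kappa$ is the unit of space and $K$ is the unit of time. The rescaled extreme eigenvalues are
\[
x_i^+(G)=\frac{\lambda_{i+1}-2\sqrt q}{\kappa},\qquad x_i^-(G)=\frac{-\lambda_{N+1-i}-2\sqrt q}{\kappa},\qquad i\ge1 .
\]
The \emph{Airy$_1$ line ensemble} $\cA=(\cA_i(t))_{i\ge1,t\in\R}$ is a stationary family of ordered continuous curves. It is the limit as $n\to\infty$ of $n^{1/6}(y_i(n^{-1/3}t)-2\sqrt n)$, where $y_1\ge\dots\ge y_n$ is the stationary GOE Dyson Brownian motion
\[
dy_i=\sqrt2\,dB_i+\sum_{j\ne i}\frac{dt}{y_i-y_j}-\frac{y_i}2\,dt;
\]
see \cite{Sodin,HZ}. The variable $\cA_1(0)$ has the Tracy--Widom distribution function $F_1$. Let $\cA^+,\cA^-$ be independent copies of $\cA$.

\begin{theorem}\label{thm:airy}
For every fixed $d\ge3$,
\[
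\Big(x_i^+\big(G^{[\lfloor tK\rfloor]}\big),\ x_i^-\big(G^{[\lfloor tK\rfloor]}\big)\Big)_{i\ge1,\,t\ge0}\longrightarrow\big(\cA_i^+(t),\cA^-_i(t)\big)_{i\ge1,\,t\ge0}
\]
in distribution, for uniform convergence of finitely many curves on compact time intervals.
\end{theorem}

The next theorem says that after a longer time the extreme eigenvalues retain no information about the initial graph.

\begin{theorem}\label{thm:mix}
Let $k/N^{2/3}\to\infty$. For every bounded continuous function $F$ of finitely many coordinates,
\[
\E\big[F\big(x^+(G^{[k]}),x^-(G^{[k]})\big)\,\big|\,G\big]\longrightarrow \E F\big(\cA^+(0),\cA^-(0)\big)\quad\text{in probability.}
\]
In particular, $\PP(G^{[k]}\text{ is Ramanujan}\mid G)\to F_1(0)^2\approx0.69$ in probability, and with probability tending to one at least one of $G^{[0]},\dots,G^{[k]}$ is Ramanujan.

If instead $k/N^{2/3}\to0$, then with probability tending to one either all or none of these graphs are Ramanujan.
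\end{theorem}

For the eigenvectors, let $j=j(N)\in\{2,\dots,N\}$ and $\hat\jmath=\min(j-1,N+1-j)$.

\begin{theorem}\label{thm:edge}
Assume that $\hat\jmath$ is bounded. If $k/N^{2/3}\to\infty$, then $\E\inr{v_j,v_j^{[k]}}^2\to0$. If $k/N^{2/3}\to0$, then
\[
\E\max_{0\le l\le k}\ \min_{\pm}\big\|v_j\pm v_j^{[l]}\big\|_2\longrightarrow0 .
\]
\end{theorem}

\begin{theorem}\label{thm:all}
Fix $\eps_0>0$ and let $j$ be arbitrary. If $k\ge N^{\eps_0}(N/\hat\jmath)^{2/3}$, then $\E\inr{v_j,v_j^{[k]}}^2\to0$.
\end{theorem}

The scales can be guessed as in \cite{BLZ}. One switching moves an eigenvalue by about $1/N$, with a random sign. The total displacement $\sqrt k/N$ reaches the spacing $N^{-2/3}\hat\jmath^{-1/3}$ when $k\approx(N/\hat\jmath)^{2/3}$. As a proportion of the edges, this equals the proportion of entries predicted in \cite{BLZ} for Wigner matrices.

\medskip\noindent{\bf Remark.}
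Theorems \ref{thm:mix} and \ref{thm:edge} lose no factor $N^{o(1)}$ on either side of the threshold. We do not prove a converse to Theorem \ref{thm:all} for unbounded $\hat\jmath$, and we do not identify the law of the overlap when $k\asymp N^{2/3}$.
\medskip

Section \ref{sec:W} contains exact identities for one switching. Section \ref{sec:inputs} states the results we quote and our two basic estimates on $W$. The eigenvalues are treated in Section \ref{sec:values} and the eigenvectors in Section \ref{sec:vectors}.

\section{Switchings and the non-backtracking resolvent}\label{sec:W}

Attach $d$ half-edges to each vertex, $M=dN$ in all. Two distinct half-edges at the same vertex are \emph{siblings}, written $g\sim e$. A graph is obtained from a perfect matching $e\mapsto\bar e$ of the half-edges. We identify the matching with its $M\times M$ permutation matrix $J$. We take $J$ uniform among the matchings that give a simple graph, so that the graph is uniform. If $P$ is the $M\times N$ incidence matrix of half-edges and vertices, then
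\[
P^TP=d,\qquad P^TJP=A,\qquad J^2=1,\qquad \tr J=0.
\]
The matrix $S=PP^T-1$ is the adjacency matrix of the sibling relation. It is invertible.

A step of the chain picks independent uniform half-edges $e,f$. It replaces the pairs $\{e,\bar e\},\{f,\bar f\}$ by $\{e,f\},\{\bar e,\bar f\}$ whenever the switching is allowed, and in that case we call the triple $(J,e,f)$ \emph{valid}. A tilde denotes a quantity after the step. We write $\Av$ for the average over $e,f$ with $J$ fixed. The map
\begin{equation}\label{eq:inv}
\iota:(J,e,f)\longmapsto(\tilde J,e,\bar e)
\end{equation}
is an involution of the set of valid triples, so it preserves their measure. If $u_g$ denotes a coordinate vector, then for a valid triple
\[
\tilde J-J=\xi:=ab^T+ba^T,\qquad a=u_e-u_{\bar f},\quad b=u_f-u_{\bar e}.
\]

For $z\notin[-2\sqrt q,2\sqrt q]$, define $\zeta$, $s$ and $m$ by
\[
z=\zeta^{-1}+q\zeta,\quad |\zeta|<q^{-1/2},\qquad s=\zeta^{-1}-q\zeta,\qquad m=-\frac{\zeta}{1-\zeta^2}.
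\]
Then $s^2=z^2-4q$. The function $m$ is the Stieltjes transform of the Kesten--McKay law, and the resolvent of the $d$-regular tree has entries $m\zeta^{\dist(x,y)}$. For $z$ outside the spectrum of $A$, put
\[
R=(A-z)^{-1},\qquad m_N=\frac1N\tr R,\qquad W=\big((\zeta S)^{-1}-J\big)^{-1},\qquad V=(1-\zeta J)P .
\]
The matrix $W$ is symmetric. For small $\zeta$ it equals $\zeta S+\zeta^2SJS+\cdots$, and $SJ$ is the non-backtracking matrix. We write $W_{ab}=a^TWb$, and similarly for other vectors, and we set $\theta=(d-2)/d$.

The next lemma is a form of the Ihara--Bass correspondence \cite{Bass}; see \cite{Ana} for related resolvent identities.

\begin{lemma}\label{lem:alg}
The matrix $W$ is well defined, and
\begin{gather}
W=-\frac{\zeta(1-\zeta J)+VRV^T}{1-\zeta^2},\qquad W\one=\frac{q\zeta}{1-q\zeta}\one,\label{eq:W}\\
WP=-qVR,\qquad P^TWP=q\zeta-q^2(1-\zeta^2)R,\label{eq:WP}\\
\begin{aligned}
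V^TV&=(d-2)(1-\zeta^2)-2\zeta(A-z),\\
V^TJV&=s(1-\zeta^2)+(1+\zeta^2)(A-z),
\end{aligned}\label{eq:VV}\\
\mu:=\Av W_{ee}=\theta(m-m_N),\qquad \omega:=\Av W_{e\bar e}=\frac sd(m-m_N).\label{eq:mu}
\end{gather}
For a valid triple,
\begin{equation}\label{eq:D}
D(z):=\frac{\det(\tilde A-z)}{\det(A-z)}=(1-W_{ab})^2-W_{aa}W_{bb}.
\end{equation}
\end{lemma}

\begin{proof}
We have $(1-\zeta SJ)(1-\zeta J)=1-\zeta^2-\zeta PP^T(J-\zeta)$, and hence $(1-\zeta SJ)V=-\zeta P(A-z)$. These two identities show that $1-\zeta SJ$ times the first right-hand side in \eqref{eq:W} is $\zeta S$. This proves the existence of $W=(1-\zeta SJ)^{-1}\zeta S$ and the formula for it. Since $S\one=q\one$ and $SP=qP$, the formulas for $W\one$ and $WP$ follow. The rest of \eqref{eq:WP} comes from $P^TV=q(1-\zeta^2)-\zeta(A-z)$. Expanding the products gives \eqref{eq:VV}, and taking the traces of $W$ and $WJ$ then gives \eqref{eq:mu}.

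Finally, the Ihara--Bass formula reads $\det(1-\zeta SJ)=(1-\zeta^2)^{M/2-N}\zeta^N\det(z-A)$. Thus $D=\det(1-W\xi)$, which is \eqref{eq:D}.
\end{proof}

For a triple $(J,e,f)$ and a half-edge $g$, put
\[
r_g=\max_{h\in\{e,\bar e,f,\bar f\}}|W_{gh}|,\qquad \chi=\max_{g\in\{e,\bar e,f,\bar f\}}r_g .
\]
If the triple is valid and $\chi$ is smaller than an absolute constant, the series $\tilde W=W+W\xi W+W\xi W\xi W+\cdots$ converges. It gives
\begin{equation}\label{eq:pert}
|\tilde W_{gh}-W_{gh}|\le Cr_gr_h,\qquad \|(\tilde W-W)u_g\|\le Cr_g\max_h\|Wu_h\| .
\end{equation}

\section{Random graph and random matrix results}\label{sec:inputs}

Constants may depend on $d$. We write $X\prec X'$, or $X=O_\prec(X')$, if $|X|\le N^{o(1)}X'$ with a deterministic and uniform $o(1)$. Fix $\eps\in(0,1/20]$ and let
\[
\cD=\big\{z:\ |\Re z|\le2\sqrt q+N^{-1/2},\ N^{-1+\eps}\le|\Im z|\le N^{-1/2}\big\}.
\]
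On $\cD$ we have $|\zeta|=q^{-1/2}+o(1)$. Let $\gamma_j$ be the point above which the Kesten--McKay law has mass $(j-3/2)/(N-1)$.

In the first lemma, the rigidity estimate is the main theorem of \cite{HMY1}. The other statements are consequences of the local law of \cite[Theorem 4.2]{HY}, which is also recalled in \cite[Section 2]{HMY2}.

\begin{lemma}[\cite{HY,HMY1}]\label{lem:local}
There are $\delta=\delta(\eps)\in(0,\eps]$, a radius $r\asymp\log N$, and a set $\Omega$ of graphs with $\PP(\Omega^c)=O(N^{-1+\eps})$, on which the following hold.
\begin{itemize}
\item[(i)] For $2\le j\le N$, $|\lambda_j-\gamma_j|\prec N^{-2/3}\hat\jmath^{-1/3}$ and $\|v_j\|_\infty\prec N^{-1/2}$.
\item[(ii)] Every ball of radius $r$ has at most $N^\eps$ vertices. For all but $N^\eps$ centers, the ball is a tree.
\item[(iii)] Let $z\in\cD$. If the ball around $x$ is a tree and $\dist(x,y)\le1$, then $|R_{xy}-m\zeta^{\dist(x,y)}|\le N^{-2\delta}$. If $\dist(x,y)>r$, then $|R_{xy}|\le N^{-2\delta}$.
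\end{itemize}
\end{lemma}

\begin{lemma}[{\cite[Theorem 1.2]{HMY2}}]\label{lem:TW}
For each sign, $(x_i^\pm(G))_{i\ge1}$ converges to $(\cA_i(0))_{i\ge1}$ in finite-dimensional distributions.
\end{lemma}

Let $\cN$ be the set of Nevanlinna functions whose measure is a locally finite sum of unit masses, called the poles. We extend these functions to $\C\setminus\R$ by $Y(\bar w)=\overline{Y(w)}$, and use the topology of locally uniform convergence. The sets $\{Y\in\cN:|Y(\ii)|\le C\}$ are compact, and convergence in $\cN$ implies vague convergence of the measures. Two elements with the same measure differ by an affine function. The normalized Stieltjes transform $Y^{\rm Ai}$ of the Airy$_1$ point process is the element of $\cN$ with poles $(\cA_i(0))_{i\ge1}$ such that $Y^{\rm Ai}(\ii t)-\sqrt{\ii t}\to0$ as $t\to\infty$.

\begin{lemma}[\cite{HZ}]\label{lem:HZ}
Let $(Y_t)_{t\in\R}$ be a continuous $\cN$-valued process. Suppose that, for some constant $C$, the law of each $Y_t$ is at most $C$ times the law of $Y^{\rm Ai}$. Suppose also that
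\begin{equation}\label{eq:SDE}
dY_t(w)=\tfrac12\partial_w\big(Y_t(w)^2+Y_t'(w)-w\big)\,dt+d\cM_t(w),
\end{equation}
where the $\cM(w)$ are continuous martingales with
\begin{equation}\label{eq:QV}
d\inr{\cM(w_1),\cM(w_2)}_t=2\,\partial_{w_1}\partial_{w_2}\frac{Y_t(w_1)-Y_t(w_2)}{w_1-w_2}\,dt .
\end{equation}
Then the poles of $(Y_t)$ have the law of $\cA$.
\end{lemma}

This is the case $\beta=1$ of the characterization theorem of \cite{HZ}. In place of domination, that theorem asks only that $Y_t$ be ``Airy-like'' along a sequence of times tending to $-\infty$. This means an upper bound on the poles and a bound on $|Y_t(w)-\sqrt w|$, with tight random constants. It is a condition on one-time laws and it holds for $Y^{\rm Ai}$, so domination implies it.

We now translate Lemma \ref{lem:local} into estimates on $W$. For $z\in\cD$ put
\[
\eta=|\Im z|,\qquad\rho=|s|,\qquad\Psi=\sqrt{\frac{\rho}{N\eta}} .
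\]
Call $z\in\cD$ \emph{admissible} if $N\eta\rho\ge c_0$, where $c_0>0$ is an arbitrary fixed constant. Since $\rho^2\ge c\eta$, admissible points satisfy
\[
c\max\big(N^{-3/4},(N\eta)^{-2}\big)\le\Psi^2\le CN^{-\eps}.
\]
By rigidity, the eigenvalue counting function is within $N^{o(1)}$ of its Kesten--McKay value. Also $|\Im m|\le C\rho$. Hence on $\Omega$, for admissible $z$,
\begin{equation}\label{eq:sums}
|m_N-m|\prec\frac1{N\eta},\qquad\sum_i\frac1{|\lambda_i-z|}\prec N,\qquad\sum_i\frac1{|\lambda_i-z|^2}\prec N^2\Psi^2 .
\end{equation}
Together with delocalization and \eqref{eq:W}, this gives, for all $g,h$,
\begin{equation}\label{eq:Wb}
|W_{gh}|\prec1,\qquad\|Wu_g\|^2\prec N\Psi^2,\qquad \frac1M\sum_hW_{gh}=O(1/N).
\end{equation}

If the entries of $R$ are replaced by their tree values, \eqref{eq:W} gives $W_{gg}=W_{g\bar g}=0$. So Lemma \ref{lem:local} implies that on $\Omega$, for all $z\in\cD$,
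\begin{equation}\label{eq:small}
\begin{aligned}
&\max(|W_{gg}|,|W_{g\bar g}|)\le N^{-\delta}&&\text{for all but $O(N^\eps)$ half-edges $g$},\\
&|W_{gh}|\le N^{-\delta}&&\text{for each $g$ and all but $O(N^\eps)$ half-edges $h$}.
\end{aligned}
\end{equation}
The exceptional sets do not depend on $z$.

Call a valid triple \emph{good} if both it and its image under $\iota$ have their graph in $\Omega$ and satisfy $\sup_{z\in\cD}\chi\le N^{-\delta}$. All other triples are \emph{bad}. The good set is invariant under $\iota$. For given $J$ and $e$, only $O(1)$ choices of $f$ are invalid, so \eqref{eq:small} yields
\begin{equation}\label{eq:bad}
\PP\big((J,e,f)\text{ is bad}\big)=O(N^{-1+\eps}).
\end{equation}

The following two lemmas are our basic estimates. The first improves the bound $N^{-\delta}$ to $\Psi$ in mean square.

\begin{lemma}\label{lem:size}
For admissible $z$, $\E[1_\Omega\chi^2]\prec\Psi^2$.
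\end{lemma}

The second says that, in a typical graph, a matched pair $(e,\bar e)$ has the same statistics as an independent pair $(e,f)$. In it, $\|\cdot\|$ is the modulus or the Hilbert--Schmidt norm.

\begin{lemma}\label{lem:dec}
Let $z,z_2$ be admissible, with $\Psi(z_2)\asymp\Psi=\Psi(z)$, and let $W=W(z)$. Let $\varphi_{gh}$ be one of
\[
\frac{W_{gh}W_{gh}(z_2)}{\Psi^2},\qquad\frac{W_{gg}W_{hh}}{\Psi^2},\qquad\frac{W_{hh}\,Wu_gu_g^TW}{N\Psi^3},\qquad\frac{W_{gh}\,Wu_gu_h^TW}{N\Psi^3}.
\]
Then $\E\big[1_\Omega\|\Av(\varphi_{e\bar e}-\varphi_{ef})\|\big]\prec N^{-\delta/2}$.
\end{lemma}

They are proved in Sections \ref{sec:size} and \ref{sec:dec}.

\section{Proof of Theorems \ref{thm:airy} and \ref{thm:mix}}\label{sec:values}

Take $\eps=1/20$. Throughout this section $w$ ranges over a fixed compact subset of $\C\setminus\R$, and $z=\pm(2\sqrt q+\kappa w)$. Such $z$ are admissible, with $\rho\asymp\Psi\asymp N^{-1/3}$. Define
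\[
Y^\pm(w)=\pm N\kappa\big(m_N(z)-m(\pm2\sqrt q)\big).
\]
This function belongs to $\cN$. Its poles are the $x_i^\pm$, together with one pole at distance of order $N^{2/3}$ that comes from $\lambda_1$. We omit the sign when only one edge is involved.

Let $\ell^\pm(w)=\log D(z)$ on good triples, with the principal branch, and let $\ell^\pm=0$ on bad triples. Then $\ell$ is analytic and of order $N^{-\delta}$, and
\begin{equation}\label{eq:ell}
\ell\circ\iota=-\ell,\qquad \tilde Y-Y=-\partial_w\ell\qquad\text{on good triples.}
\end{equation}
For functions of $J$, write $X\simeq X'$ if $\E[1_\Omega|X-X'|]\le N^{-2/3-c}$ for some $c>0$, locally uniformly in the spectral parameters. By Cauchy's formula, such a relation between analytic functions may be differentiated.

The main step is the computation of the generator.

\begin{lemma}\label{lem:gen}
At either edge,
\[
\Av\ell(w)\simeq-\frac{Y(w)^2+Y'(w)-w}{2K},\qquad\Av[\ell(w_1)\ell(w_2)]\simeq\frac2K\,\frac{Y(w_1)-Y(w_2)}{w_1-w_2}.
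\]
Moreover, $\Av[\ell^+(w_1)\ell^-(w_2)]\simeq0$.
\end{lemma}

Rigidity only gives $Y\prec1$ on $\Omega$. The next lemma removes the factor $N^{o(1)}$.

\begin{lemma}\label{lem:mom}
Locally uniformly in $w$, and with an absolute constant $C$,
\[
\E\big[1_\Omega|Y(w)^2-w|^2\big]\le C\big(|w|\,|\Im w|^{-2}+|\Im w|^{-4}\big)+o(1).
\]
In particular, $\E[1_\Omega|Y(\ii t)-\sqrt{\ii t}|]\le C/t+o(1)$ for $t\ge1$.
\end{lemma}

We first deduce the theorems from these lemmas. Let $k/N^{2/3}\to\infty$, and let $\mathcal B$ be a set of graphs, depending on $N$, with $\PP(G\in\mathcal B)\ge c>0$. Consider the graphs $G^{[k+\lfloor tK\rfloor]}$, which are defined for $t$ in any compact subset of $\R$ once $N$ is large. We claim that, \emph{conditionally on $G\in\mathcal B$}, their rescaled extreme eigenvalues converge to $(\cA^+,\cA^-)$. Let $Y^\pm_{N,t}$ be the functions $Y^\pm$ of these graphs. The conditioning does not change the transition rule, and it multiplies expectations of nonnegative variables by at most $1/c$.

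\medskip\noindent\emph{One-time laws.}
Without conditioning, $Y^\pm$ is tight by Lemma \ref{lem:mom}. By Lemma \ref{lem:TW}, the poles of any limit $Y$ form an Airy$_1$ point process. By Lemma \ref{lem:mom} again, $Y(\ii t)-\sqrt{\ii t}\to0$ in probability. This fixes the affine part of $Y$, so $Y$ has the law of $Y^{\rm Ai}$. With conditioning, every limit law of $Y^\pm_{N,t}$ is therefore at most $1/c$ times that of $Y^{\rm Ai}$.

\medskip\noindent\emph{The limiting equation.}
Fix $T$. By \eqref{eq:bad}, all steps with $|t|\le T$ are good with probability $1-O(N^{-1/3+\eps})$. On this event the increments of $Y^\pm_{N,t}(w)$ are the variables $-\partial_w\ell^\pm$. Decompose the partial sums of these variables into a predictable part and a martingale. Both have jumps of order $N^{-\delta}$.

By Lemma \ref{lem:gen}, the predictable part differs from the time integral of the drift in \eqref{eq:SDE} by $o(1)$ in probability, uniformly in $t$. Its total variation is tight, so the sum of the squares of its increments tends to zero. Lemma \ref{lem:gen} then shows that the predictable brackets of the martingales are within $o(1)$ of the integral of \eqref{eq:QV}. Brackets between the two edges tend to zero.

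On $\Omega$, the integrands in \eqref{eq:SDE} and \eqref{eq:QV} are bounded in $L^2$, by Lemma \ref{lem:mom} and Cauchy's formula. Their time integrals thus have tight $1/2$-H\"older norms. It follows that the predictable parts and the martingales are tight, with continuous limits \cite[Theorem VI.4.13]{JS}. Applying this to a countable dense set of $w$ containing $\ii$, we see that $(Y_N^+,Y_N^-)$ is tight and that every subsequential limit $(Y^+_t,Y^-_t)_{t\in\R}$ is a continuous $\cN^2$-valued process.

The integrands are continuous functions on $\cN$, and the jumps vanish uniformly. By the usual convergence theorem for martingales \cite[Section IX.1]{JS}, both components of the limit solve \eqref{eq:SDE}--\eqref{eq:QV} in their joint filtration, and $\inr{\cM^+(w_1),\cM^-(w_2)}=0$. The brackets are integrable, so the $\cM^\pm$ are square-integrable martingales. By Lemma \ref{lem:HZ}, the poles of each component form an Airy$_1$ line ensemble.

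\medskip\noindent\emph{Independence of the edges.}
We adapt the argument of \cite[Theorem 4.10.1]{EK}. Let $\mathcal I^\pm$ be the set of variables $H\,(L_{t\wedge\tau}-L_{t_0})$ with $t_0<t$. Here $L$ is the real or imaginary part of some $\cM^\pm(w)$, $H$ is a bounded real function of $(Y^\pm_u)_{u\le t_0}$, and $\tau$ is the first time after $t_0$ at which $|L-L_{t_0}|$ reaches a given level. These variables are bounded stochastic integrals. Orthogonality of the martingales gives
\[
\E I^+=\E I^-=\E[I^+I^-]=0\qquad(I^\pm\in\mathcal I^\pm).
\]

Suppose that a change of measure with bounded density keeps all $I^+$ centered. Then $Y^+$ still satisfies the hypotheses of Lemma \ref{lem:HZ} in its own filtration. Its law is therefore unchanged, since $Y_t^+$ is determined by its poles. The densities $1+\alpha I^-$, for small $\alpha$, have this property. Hence $\E[F(Y^+)I^-]=0$ for every bounded $F$. This says that any bounded density $F(Y^+)$ keeps all $I^-$ centered, and so leaves the law of $Y^-$ unchanged. Thus $Y^+$ and $Y^-$ are independent.

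\medskip\noindent\emph{Convergence of the curves.}
Pass to an almost surely convergent representation. Whenever $t_N\to t$, the poles of $Y_{N,t_N}$ converge vaguely to those of $Y_t$. To obtain uniform convergence of the ordered curves, it remains to prove that $\sup_{|t|\le T}x_1^\pm$ is bounded above in probability.

Take $L$ large. With probability close to one, for large $N$, we have $x_1^\pm<L$ at $t=0$, and there is no pole in $[L,L+2]$ at any time $|t|\le T$. We check that no pole jumps across this interval in a good step. Let $n(x)$ be the change in the number of eigenvalues above $x$. The matrix $\tilde A-A$ has one positive and one negative eigenvalue, so $|n|\le1$. For $E=\pm(2\sqrt q+\kappa(L+1))$, the function $n$ is constant on $[E-\kappa,E+\kappa]$. With $\eta=N^{-3/4}$ we get, modulo $2\pi$,
\[
\arg D(E+\ii\eta)=\int\frac{\eta\,n(x)\,dx}{(x-E)^2+\eta^2}=\pi n(E)+o(1).
\]
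Since $D=1+o(1)$ by \eqref{eq:D}, it follows that $n(E)=0$. The claim is proved.

\medskip
Taking for $\mathcal B$ the set of all graphs and using stationarity gives Theorem \ref{thm:airy}.

Suppose that the first assertion of Theorem \ref{thm:mix} fails. After replacing $F$ by $-F$ if necessary, the conditional expectation exceeds its proposed limit by a fixed amount, along a subsequence, on a set $\mathcal B$ of probability bounded below. This contradicts the claim. The same argument applies to the indicator of the Ramanujan property, because $F_1$ is continuous.

Now fix an integer $p$. By the Markov property and stationarity, the probability that none of the graphs $G^{[i\lfloor k/p\rfloor]}$, $1\le i\le p$, is Ramanujan tends to $(1-F_1(0)^2)^p$. This is arbitrarily small for large $p$. Finally, the assertion for $k=o(N^{2/3})$ follows from Theorem \ref{thm:airy}, since $\cA_1^\pm$ is continuous and $\cA_1^\pm(0)\ne0$ almost surely. \qed

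\subsection{Proof of Lemma \ref{lem:size}}\label{sec:size}

Let $h$ be a uniformly chosen sibling of $e$, and put
\[
\Lambda=\E\big[1_\Omega(\chi^2+|W_{\bar e\bar h}|^2)\big].
\]
We show that every entry involved in $\Lambda$ has mean square on $\Omega$ at most
\begin{equation}\label{eq:target}
N^{o(1)}\Psi^2+CN^{-2\delta}\Lambda .
\end{equation}
This implies the lemma. By \eqref{eq:Wb} and \eqref{eq:bad}, bad triples contribute $O_\prec(N^{-1+\eps})$, which is smaller than $\Psi^2$.

The entries $W_{ef},W_{e\bar f},W_{\bar ef},W_{\bar e\bar f}$ have independent uniform indices, and \eqref{eq:Wb} applies directly. For $W_{e\bar e}$, and likewise $W_{f\bar f}$, the involution and \eqref{eq:pert} give
\[
\E\big[\good|W_{e\bar e}|^2\big]=\E\big[\good|\tilde W_{ef}|^2\big]\le2\,\E\big[1_\Omega|W_{ef}|^2\big]+CN^{-2\delta}\Lambda .
\]

A valid switching does not change the partner of $h$. In the same way,
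\[
\E\big[\good|W_{\bar e\bar h}|^2\big]=\E\big[\good|\tilde W_{f\bar h}|^2\big]\le2\,\E\big[1_\Omega|W_{f\bar h}|^2\big]+CN^{-2\delta}\,\E\big[1_\Omega r_{\bar h}^2\big].
\]
The pairs $(f,\bar h)$ and $(\bar f,\bar h)$ are uniform. The identity $W=\zeta S+\zeta SJW$ gives $W_{e\bar h}=\zeta\sum_{g\sim e}W_{\bar g\bar h}$. Each term of this sum is a diagonal entry or an entry of the type $W_{\bar e\bar h}$. Hence $\E[1_\Omega r_{\bar h}^2]\le C\Lambda$, and \eqref{eq:target} holds for $W_{\bar e\bar h}$.

It remains to treat the vector $x=(W_{ee})_e$. We have $W=\zeta S+\zeta^2SJS+\zeta^2SJWJS$. Since there are no loops, the diagonal of this identity reads
\[
(1-\zeta^2SJ)x=\zeta^2y,\qquad y_e=\sum_{g,h\sim e,\ g\ne h}W_{\bar g\bar h}.
\]
The operator on the left preserves $\C\one$ and $\one^\perp$. Its inverse is $1+W(z_*)J$, where $z_*=\zeta^{-2}+q\zeta^2$. As $|\zeta^2|<1/q$, the point $z_*$ lies outside the ellipse with semi-axes $q+1$ and $q-1$. On $\Omega$ it is therefore at distance at least $c$ from $\lambda_2,\dots,\lambda_N$. By \eqref{eq:W}, the inverse is bounded on $\one^\perp$. Thus
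\[
\Av|W_{ee}|^2\le|\mu|^2+C\Av|y_e|^2 .
\]
We have $|\mu|\prec\Psi$ by \eqref{eq:mu} and \eqref{eq:sums}, and the terms of $y_e$ were estimated in the previous paragraph. \qed

\subsection{Proof of Lemma \ref{lem:dec}}\label{sec:dec}

In this proof $\chi$ and $r_g$ are maximized over $z$ and $z_2$. Put $x=\varphi_{e\bar e}-\varphi_{ef}$ and $X=\Av x$. Note that $x\circ\iota=\tilde\varphi_{ef}-\tilde\varphi_{e\bar e}$. By \eqref{eq:Wb} and \eqref{eq:pert}, on good triples,
\begin{equation}\label{eq:anti}
\|x\|\prec1+\frac{\chi^2}{\Psi^2},\qquad\|x+x\circ\iota\|\prec N^{-\delta}\Big(1+\frac{\chi^2}{\Psi^2}\Big).
\end{equation}
On $\Omega$ we also have the crude bound $\|\varphi_{gh}\|\prec\Psi^{-2}$. Since $N^{-1+\eps}\Psi^{-2}\le N^{-\delta}$, any set of measure $O(N^{-1+\eps})$ contributes $O_\prec(N^{-\delta})$ to the averages below.

We first show that, for every good triple,
\begin{equation}\label{eq:slow}
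\|\tilde X-X\|\prec N^{-\delta}.
\end{equation}
Let $g$ be uniform, and let $h$ be either $\bar g$ or an independent uniform half-edge. Put $r_*=r_g+r_h$. By \eqref{eq:Wb}, the mean of $r_*^2$ is $O_\prec(\Psi^2)$. By \eqref{eq:small}, outside a proportion $O(N^{-1+\eps})$ of the pairs, the partner of $g$ is unchanged and $r_*,W_{gg},W_{gh},W_{hh}$ are all $O(N^{-\delta})$. For such pairs, \eqref{eq:pert} gives
\[
\|\tilde\varphi_{gh}-\varphi_{gh}\|\prec N^{-\delta}\Big(\frac{r_*}\Psi+\frac{r_*^2}{\Psi^2}\Big).
\]
Averaging over $(g,h)$ proves \eqref{eq:slow}.

Now let $U=X/\max(\|X\|,N^{-\delta/2})$, which is a function of $J$ alone. We have $\|U\|\le1$, and \eqref{eq:slow} gives $\|\tilde U-U\|\prec N^{-\delta/2}$ on good triples. With the real inner product associated with $\|\cdot\|$,
\[
\E[1_\Omega\|X\|]\le N^{-\delta/2}+\E[1_\Omega\inr{X,U}]=N^{-\delta/2}+\E[\good\inr{x,U}]+O_\prec(N^{-\delta}).
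\]
By invariance under $\iota$,
\[
2\,\E[\good\inr{x,U}]=\E\big[\good\inr{x,U-\tilde U}\big]+\E\big[\good\inr{x+x\circ\iota,\tilde U}\big].
\]
Both terms are $O_\prec(N^{-\delta/2})$, by \eqref{eq:anti} and Lemma \ref{lem:size}. \qed

\subsection{Proof of Lemma \ref{lem:gen}}

By \eqref{eq:D}, on good triples,
\begin{equation}\label{eq:logD}
\ell=-2W_{ab}-W_{ab}^2-W_{aa}W_{bb}+O(\chi^3).
\end{equation}
Lemma \ref{lem:size} gives $\E[\good\chi^3]\prec N^{-2/3-\delta}$, so cubic terms are negligible. By \eqref{eq:Wb} and \eqref{eq:bad}, we may average the other terms over all pairs $(e,f)$.

We need two traces. Let $z_1,z_2$ be near either edge, and use superscripts $1,2$ for the corresponding matrices. By \eqref{eq:W} and \eqref{eq:sums}, on $\Omega$,
\[
\tr W^1W^2=\frac1{(1-\zeta_1^2)(1-\zeta_2^2)}\sum_i\frac{\big(d(1+\zeta_1\zeta_2)-(\zeta_1+\zeta_2)\lambda_i\big)^2}{(\lambda_i-z_1)(\lambda_i-z_2)}+O_\prec(N).
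\]
The same formula holds for $\tr W^1JW^2J$, with numerator $((1+\zeta_1\zeta_2)\lambda_i-(\zeta_1+\zeta_2)d)^2$.

If $z_1,z_2$ are at the same edge, the two numerators equal $(q-1)^4/q^2$ and $0$, respectively, up to $O(N^{-1/3}+|\lambda_i-z_1|)$. If they are at opposite edges, then $\sum_i|\lambda_i-z_1|^{-1}|\lambda_i-z_2|^{-1}\prec N$. In both cases, \eqref{eq:sums} gives
\[
\Av[W^1_{ef}W^2_{ef}]\simeq\frac{\theta^2}{N^2}\tr R^1R^2,\qquad\Av[W^1_{ef}W^2_{\bar e\bar f}]\simeq0 .
\]

Next expand
\begin{gather*}
W_{ab}=W_{ef}+W_{\bar e\bar f}-W_{e\bar e}-W_{f\bar f},\\
W_{aa}=W_{ee}+W_{\bar f\bar f}-2W_{e\bar f},\qquad W_{bb}=W_{ff}+W_{\bar e\bar e}-2W_{\bar ef}.
\end{gather*}
Consider the product of an entry involving both $e$ and $f$ with a factor involving only one of them. By the row sum in \eqref{eq:Wb}, its average is $O_\prec(1/N)$. Also $\omega\prec N^{-2/3}$. Using the first two cases of Lemma \ref{lem:dec}, we obtain
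\begin{align*}
\Av W_{ab}&\simeq-2\omega,\\
\Av[W^1_{ab}W^2_{ab}]&\simeq2\Av[W^1_{ef}W^2_{ef}]+2\Av[W^1_{e\bar e}W^2_{e\bar e}]\simeq\frac{4\theta^2}{N^2}\tr R^1R^2,\\
\Av[W_{aa}W_{bb}]&\simeq2\mu^2+2\Av[W_{ee}W_{\bar e\bar e}]\simeq4\mu^2 .
\end{align*}
Since $K=(N\kappa)^2/(8\theta^2)$, \eqref{eq:logD} now yields
\begin{equation}\label{eq:pregen}
\Av\ell\simeq-4(\mu^2-\omega)-\frac{\kappa^2\tr R^2}{2K},\qquad\Av[\ell^1\ell^2]\simeq\frac{2\kappa^2}{K}\tr R^1R^2 .
\end{equation}
At a single edge, $\kappa^2\tr R^1R^2=(Y(w_1)-Y(w_2))/(w_1-w_2)$, which is $Y'(w)$ when $w_1=w_2=w$. At opposite edges it is $O_\prec(N^{-1/3})$. This proves the two statements about products.

For the mean, note that $s^2=4\sqrt q\,\kappa w+O(\kappa^2)$. Since $\zeta=(z-s)/(2q)$, Taylor's formula gives $m(z)-m(\pm2\sqrt q)=s/(2d\theta^2)+O(\kappa)$. By the choice of $\kappa$,
\begin{equation}\label{eq:scale}
\pm\frac{N\kappa s}{2d\theta^2}=\sqrt w+O(N^{-2/3}),\qquad\pm N\kappa(m_N-m)=Y-\sqrt w+O(N^{-1/3}).
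\end{equation}
Hence, by \eqref{eq:mu},
\[
\mu^2-\omega\simeq\frac{(Y-\sqrt w)^2+2\sqrt w\,(Y-\sqrt w)}{8K}=\frac{Y^2-w}{8K}.
\]
Inserting this in \eqref{eq:pregen} finishes the proof. \qed

\subsection{Proof of Lemma \ref{lem:mom}}

We derive a loop equation and use it as Bourgade, Mody and Pain \cite{BMP} do for $\beta$-ensembles. We may assume $t=\Im w>0$. Put $F=\overline{Y(w)^2-w}$. On $\Omega$, both $Y$ and $F$ are $O_\prec(1)$. By \eqref{eq:ell},
\[
\E[\ell(w)F]=-\tfrac12\E\big[\ell(w)(\tilde F-F)\big]=\E\big[\ell(w)\ell'(\bar w)Y(\bar w)\big]-\tfrac12\E\big[\ell(w)\ell'(\bar w)^2\big].
\]
The last term is $O_\prec(N^{-2/3-\delta})$, by Lemma \ref{lem:size} and Cauchy's formula. Lemma \ref{lem:gen} therefore gives
\[
\E\Big[1_\Omega\Big(|F|^2+FY'(w)+4Y(\bar w)\sum_x\frac1{(x-w)(x-\bar w)^2}\Big)\Big]=o(1),
\]
where $x$ runs over the poles of $Y$.

We have $\sum_x|x-w|^{-2}\le|Y(w)|/t$. The second and third terms are thus bounded by $|F||Y|/t$ and $4|Y|^2/t^2$. It follows that
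\[
\E[1_\Omega|F|^2]\le9t^{-2}\,\E[1_\Omega|Y|^2]+o(1)\le9t^{-2}\big(|w|+\E[1_\Omega|F|]\big)+o(1).
\]
This implies the first assertion. The second follows from $|Y(\ii t)+\sqrt{\ii t}|\ge\Im\sqrt{\ii t}=\sqrt{t/2}$. \qed

\section{Proof of Theorems \ref{thm:edge} and \ref{thm:all}}\label{sec:vectors}

We follow the spectral measure of the current graph at an eigenvector of the initial graph. For a real unit vector $v\perp\one$, let $\Gamma(z)=v^TR(z)v$. The error bounds in the next lemma are uniform in $v$, so $v$ may depend on the past of the chain. At the edge, the first formula agrees with the drift under Dyson Brownian motion that underlies the eigenvector moment flow of \cite{BY}.

\begin{lemma}\label{lem:vec}
For admissible $z$,
\begin{align*}
\Av\big[\good(\tilde\Gamma-\Gamma)\big]&=\frac4M\Big(\big(s-2(d-2)\mu\big)\Gamma'+\frac{(d-2)^2}M\Gamma''\Big)+\mathcal E_1\\
&=\frac{4s}M\,\Gamma'+\mathcal E_2,
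\end{align*}
where
\[
\E\Big[1_\Omega\sup_v|\mathcal E_1|\Big]\prec N^{1-\delta/2}\Psi^3,\qquad\E\Big[1_\Omega\sup_v|\mathcal E_2|\Big]\prec\frac{N^{-\delta}}{N\eta^2}.
\]
\end{lemma}

The proof is in Section \ref{sec:vec}. From now on $v=v_j$, and $\Gamma_l$ is the function $\Gamma$ of $G^{[l]}$. We always have $|\Gamma_l|\le\eta^{-1}$, $|\Gamma_l'|\le\eta^{-2}$ and $|\Gamma_l''|\le2\eta^{-3}$.

\medskip\noindent\emph{A criterion for sensitivity.}
Put $\pi(l)=\E\inr{v_j,v_j^{[l]}}^2$. This is the autocorrelation of the matrix-valued function $v_jv_j^T$ along a reversible chain. It is thus the $l$-th moment of a probability measure on $[-1,1]$, and $\pi(k)\le\pi(l)$ for every even $l\le k$. As $\pi\ge0$, we get $\pi(k)\le\frac2k\sum_{l<k}\pi(l)$.

The function $\bar\Gamma=\frac1k\sum_{l<k}\E\Gamma_l$ is the Stieltjes transform of a probability measure. That measure gives mass at most $2\eta_0|\bar\Gamma(E+\ii\eta_0)|$ to $[E-\eta_0,E+\eta_0]$. Integrating $\bar\Gamma'$ from $E+\ii\eta_0$ to $E+\ii L\eta_0$, we find, for all $E\in\R$, $\eta_0>0$ and $L>1$,
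\begin{equation}\label{eq:crit}
\pi(k)\le2\,\PP(|\lambda_j-E|>\eta_0)+\frac4L+4\sup_{\eta_0\le\eta\le L\eta_0}\eta^2|\bar\Gamma'(E+\ii\eta)| .
\end{equation}

To estimate $\bar\Gamma'$, we average Lemma \ref{lem:vec} over the first $k$ steps. The increments of $\Gamma_l$ telescope. By \eqref{eq:bad}, the averaged left-hand side is at most $C\eta^{-1}(k^{-1}+N^{-1+\eps})$ in modulus. Multiply by $N\eta^2/\rho$, and use $\eta/\rho\le CN^{-1/4}$ and $N^2\Psi^3\eta^2/\rho=\sqrt{N\eta\rho}$. The two formulas of the lemma give
\begin{align}
\eta^2|\bar\Gamma'(z)|&\le C\Big(\frac{N\eta}{\rho k}+\frac{\E[1_\Omega|\mu|]}\rho+\frac1{N\eta\rho}\Big)+N^{-\delta/2+o(1)}\sqrt{N\eta\rho},\label{eq:fine}\\
\eta^2|\bar\Gamma'(z)|&\le C\,\frac{N\eta}{\rho k}+\frac{N^{-\delta+o(1)}}\rho .\label{eq:crude}
\end{align}

\medskip\noindent\emph{Proof of Theorem \ref{thm:edge}.}
By passing to subsequences, we may assume that $\hat\jmath=i$ is constant and that the edge is fixed. The two edges are treated identically, so let $j=i+1$. Take $\eps=1/20$.

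Suppose that $k/N^{2/3}\to\infty$. Use \eqref{eq:crit} with $E=2\sqrt q$ and $\eta_0=L\kappa$. For $\eta=t\kappa$ with $L\le t\le L^2$, we have
\[
\rho\asymp t^{1/2}N^{-1/3},\qquad N\eta\rho\asymp t^{3/2},\qquad N\eta/\rho\asymp t^{1/2}N^{2/3}.
\]
By \eqref{eq:scale} and Lemma \ref{lem:mom}, $\E[1_\Omega|\mu|]/\rho\le Ct^{-3/2}+o(1)$. So \eqref{eq:fine} and Lemma \ref{lem:TW} give
\[
\limsup_{N\to\infty}\pi(k)\le2\,\PP(|\cA_i(0)|\ge L)+C/L .
\]
Letting $L\to\infty$ proves the first assertion.

Now suppose that $k/N^{2/3}\to0$, and put $\Phi_l(w)=\kappa\Gamma_l(2\sqrt q+\kappa w)$. For $w$ in a compact set, we have $|s|+\E[1_\Omega|\mu|]=O(N^{-1/3})$ and $N\Psi^3=O(1)$. By Lemma \ref{lem:vec} and \eqref{eq:bad}, the conditional mean of $\Phi_{l+1}-\Phi_l$ given the past has $L^1$ norm $O(\kappa)$. Hence, for every stopping time $\tau\le k$,
\[
\E\,\big|\E[\Phi_\tau(w)-\Phi_0(w)\mid G]\big|=O(k\kappa)=o(1).
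\]
By Cauchy's formula, we may take the supremum over a compact set of $w$ inside the outer expectation. Since $x_i^+(G)$ is tight, we may therefore choose $w=x_i^+(G)+\ii$. At this point $\Im\Phi_0=1$, and
\[
1-\Im\Phi_\tau(w)=\sum_{n\ge1}\inr{v_j,v_{n+1}^{[\tau]}}^2\frac{\Delta_n^2}{1+\Delta_n^2},\qquad\Delta_n=x_n^+(G^{[\tau]})-x_i^+(G).
\]
So this nonnegative sum tends to zero in probability.

The points $\cA_n(0)$ are almost surely distinct. By Theorem \ref{thm:airy}, $\min_{n\ne i}|\Delta_n|$ is thus bounded away from zero in probability. It follows that $\inr{v_j,v_j^{[\tau]}}^2\to1$ in probability. To conclude, fix $\alpha>0$ and let $\tau$ be the minimum of $k$ and the first time at which this overlap is below $1-\alpha$. \qed

\medskip\noindent\emph{Proof of Theorem \ref{thm:all}.}
We may assume $\eps_0\le1/10$. Put $\rho_j=(\hat\jmath/N)^{1/3}$, so that $|\gamma_j^2-4q|\asymp\rho_j^2$. Use \eqref{eq:crit} with $E=\gamma_j$, $\eta_0=N^{\alpha-1}/\rho_j$ and $L$ fixed, where $0<\alpha\le\eps_0/2$ will be chosen below. By rigidity, the probability in \eqref{eq:crit} tends to zero. For $\eta_0\le\eta\le L\eta_0$ we have $\eta\le N^{-1/2}$ and $\rho^2\asymp\rho_j^2+\eta$. Hence
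\[
\rho\ge c\rho_j,\qquad cN^\alpha\le N\eta\rho\le CN^{3\alpha/2},\qquad\frac{N\eta}{\rho k}\le CN^{\alpha-\eps_0}.
\]

Let $\delta_1=\delta(\eps_0/2)$. There are two cases.
\begin{itemize}
\item If $\rho_j\ge N^{-\delta_1/2}$, take $\eps=\alpha=\eps_0/2$. The points $E+\ii\eta$ are admissible, and the right-hand side of \eqref{eq:crude} tends to zero.
\item If $\rho_j<N^{-\delta_1/2}$, take $\eps=\delta_1/2$ and $\alpha=\delta(\eps)/2$. The points are again admissible. By \eqref{eq:sums}, $|\mu|/\rho\prec(N\eta\rho)^{-1}$ on $\Omega$, so the right-hand side of \eqref{eq:fine} tends to zero.
\end{itemize}
In both cases $\limsup\pi(k)\le4/L$, and $L$ is arbitrary. \qed

\subsection{Proof of Lemma \ref{lem:vec}}\label{sec:vec}

Work on $\Omega$. Put $y=WPv=-qVRv$ and $Q=q^2(1-\zeta^2)$. By \eqref{eq:Wb} and $v\perp\one$,
\[
\sum_gy_g=0,\qquad\|y\|_2\le C/\eta,\qquad\|y\|_\infty^2\prec N\Psi^2 .
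\]
Write $y_a=a^Ty$ and $y_b=b^Ty$. By \eqref{eq:WP} and the series for $\tilde W$, on good triples,
\begin{equation}\label{eq:dGamma}
-Q(\tilde\Gamma-\Gamma)=2y_ay_b+\big(y_a^2W_{bb}+2y_ay_bW_{ab}+y_b^2W_{aa}\big)+O\big(\chi^2(|y_a|^2+|y_b|^2)\big).
\end{equation}
We may average the explicit terms over all $(e,f)$. By \eqref{eq:bad}, this costs $O_\prec(N^\eps\Psi^2)$ in expectation, which is within both error bounds. From \eqref{eq:W} and \eqref{eq:VV},
\begin{equation}\label{eq:forms}
\begin{aligned}
y^TJy&=Qs\,\Gamma'+O(\eta^{-1}),& y^TWy&=-\tfrac12Q(d-2)^2\Gamma''+O(\eta^{-2}),\\
y^Ty&=Q(d-2)\Gamma'+O(\eta^{-1}),\quad& y^TJWJy&=O(\rho^2\eta^{-3}+\eta^{-2}).
\end{aligned}
\end{equation}

The first term in \eqref{eq:dGamma} has average $-4M^{-1}y^TJy$. On good triples the remaining terms are $O(N^{-\delta}(|y_a|^2+|y_b|^2))$, and this has average $O(N^{-\delta}/(N\eta^2))$. Together with \eqref{eq:forms} and $\eta\le N^{-1/2}$, this proves the bound on $\mathcal E_2$.

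We turn to $\mathcal E_1$. By Lemma \ref{lem:size}, the remainder in \eqref{eq:dGamma} contributes at most
\[
N^{o(1)}\,N\Psi^2\,N^{-\delta}\,\E[1_\Omega\chi]\prec N^{1-\delta}\Psi^3 .
\]
Expand the second-order terms, using $\sum_gy_g=0$ and the row sum in \eqref{eq:Wb}. Up to $O_\prec(\Psi^2)$,
\begin{align*}
\Av[y_a^2W_{bb}]=\Av[y_b^2W_{aa}]&=\frac{2\mu}My^Ty+2\Av[y_e^2W_{\bar e\bar e}]+\frac4{M^2}y^TJWJy,\\
\Av[y_ay_bW_{ab}]&=\frac2{M^2}\big(y^TWy+y^TJWJy\big)+2\Av[y_ey_{\bar e}W_{e\bar e}]+\frac{2\omega}My^TJy .
\end{align*}
Now use the last two cases of Lemma \ref{lem:dec}, evaluated as quadratic forms at $Pv$. They allow us to replace $\Av[y_e^2W_{\bar e\bar e}]$ by $\mu M^{-1}y^Ty$, and $\Av[y_ey_{\bar e}W_{e\bar e}]$ by $M^{-2}y^TWy$. The supremum over $v$ of the error has expectation $O_\prec(N^{1-\delta/2}\Psi^3)$.

The terms containing $y^TJWJy$ or $\omega$, together with the remainders in \eqref{eq:forms}, contribute
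\[
O_\prec\Big(\frac1{N\eta}+\frac{\rho}{N^2\eta^3}\Big)=O_\prec\Big(\frac{\rho}{N\eta^2}\Big(\frac\eta\rho+\frac1{N\eta}\Big)\Big)=O_\prec\big(N^{1-\delta}\Psi^3\big).
\]
What remains of the average of \eqref{eq:dGamma} is
\[
-\frac4My^TJy+\frac{8\mu}My^Ty+\frac8{M^2}y^TWy .
\]
Substituting \eqref{eq:forms} and dividing by $-Q$ gives the first formula of the lemma. \qed

\end{document}
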